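\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Op}{\mathbb O_p}
\newcommand{\dif}{\partial}
\newcommand{\DC}{\mathcal D}
\newcommand{\UC}{\mathcal U}
\newcommand{\VC}{\mathcal V}
\newcommand{\BC}{\mathcal B}
\newcommand{\HOM}{\mathrm{HOM}}
\newcommand{\RHOM}{\mathbf R\mathrm{HOM}}
\newcommand{\END}{\mathrm{END}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\la}{\lambda}

\title{A categorification of finite-dimensional small quantum groups}
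\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We categorify the finite-dimensional small quantum groups of types $A$, $D$, $E$ at a prime root of unity by smooth and proper monoidal categories. The same construction recovers the categorification of the idempotented form and determines its higher $K$-groups.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\paragraph{Background.}
The program of Crane and Frenkel \cite{CF} asks for a categorical lift of Lusztig's small quantum group \cite{Lu1}, a finite-dimensional algebra attached to a simple Lie algebra $\mathfrak g$ and a root of unity. At a prime root of unity, Khovanov \cite{Kh} proposed to work with $p$-DG algebras in characteristic $p$. Their Grothendieck groups are modules over
\[
\Op=\Z[q]/(1+q^2+\dots+q^{2(p-1)}).
\]
Khovanov and Qi \cite{KQ} categorified the positive half of small quantum $\mathfrak{sl}_2$ in this way. They also found a differential on simply-laced Khovanov--Lauda--Rouquier (KLR) algebras, and conjectured that it does the same in higher rank. Elias and Qi \cite[Theorem 6.11]{EQ1} then proved that
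\begin{equation}\label{eq-EQ}
K_0(\UC,\dif_{\pm1})\cong \dot u_{\Op}(\mathfrak{sl}_2),
\end{equation}
where $\UC$ is Lauda's $2$-category. Later work treats divided powers for $\mathfrak{sl}_2$ \cite{EQ2}, the positive half of $\mathfrak{sl}_3$ \cite{St}, and derivations of $\UC(\mathfrak g)$ in higher rank \cite{GL}.

The algebra in \eqref{eq-EQ} has infinite rank, with one idempotent for each integral weight. Its structure constants are periodic in the weight, and Lusztig's algebra appears only when weights are identified modulo a period. This identification cannot be made in the presentation of $\UC$, where the main relation in weight $\la$ has $|\la|$ summands. Nor is $\UC$ finite in a homological sense, since its algebra of bubbles has infinite-dimensional cohomology. Finally, Elias and Qi point out that their method sees only $K_0$.

This paper removes these three restrictions, in every type $A$, $D$, $E$. We use only one of the two adjunctions between $E$ and $F$, so that there are no bubbles, and we impose the commutation relation only up to quasi-isomorphism. In this form it depends on the weight only modulo $p$.

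\paragraph{Outline.}
Let $\mathfrak g$ be of type $A$, $D$ or $E$, with weight lattice $X$, and let $p$ be any prime. For each subgroup $Y\subset pX$ we construct a triangulated $2$-category $\VC_Y$ with object set $X/Y$. We prove (Theorem \ref{thm-main}) that
\[
K_0(\VC_Y)\cong u_Y,\qquad K_n(\VC_Y)\cong u_Y\otimes_\Z K_n(\Bbbk)\quad(n\geq0),
\]
where $\Bbbk$ is the ground field and $u_Y$ is the small quantum group over $\Op$ with weights in $X/Y$. If $Y$ has finite index, then $\VC_Y$ is a monoidal category with a finite full exceptional collection, and it is smooth and proper. For $Y=2pX$, the ring $u_Y$ is an integral form of Lusztig's algebra with $K_i^{2p}=1$. For $Y=pX$ and $p$ odd, it is a form of the algebra of dimension $p^{\dim\mathfrak g}$ with $K_i^p=1$. We know of no earlier $p$-DG categorification of these algebras, even for $\mathfrak{sl}_2$.

At the other extreme $Y=0$, a monoidal functor from $\VC_0$ to the compact derived category of $\UC(\mathfrak g)$ induces an isomorphism on every $K_n$ (Theorem \ref{thm-comparison}). Hence
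\[
K_n(\UC(\mathfrak g),\dif)\cong\dot u_{\Op}(\mathfrak g)\otimes_\Z K_n(\Bbbk).
\]
The isomorphism \eqref{eq-EQ} is the case $\mathfrak g=\mathfrak{sl}_2$, $n=0$.

Chapter \ref{sec-exc} collects the homological tools. We rely on exceptional collections where \cite{EQ1} relies on positive gradings. Qi \cite{Qi2} has shown that the positivity argument needs a gap in the degrees, and we use it only once, in a case where there is such a gap. In Chapter \ref{sec-KLR} we find exceptional collections for $p$-DG KLR algebras, starting from the standard modules of Brundan, Kleshchev and McNamara \cite{BKM}. This gives the Dynkin case of the conjecture of Khovanov and Qi. In Chapter \ref{sec-periodic} we construct $\VC_Y$. Its underlying diagrammatic category is Rouquier's \cite{Ro} without the inversion relation, which Qunell \cite{Qu} has used for quantum boson algebras. The main theorems are proved in Chapter \ref{sec-decat}.

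Like \eqref{eq-EQ}, our results concern the algebra structure only. We do not lift the coproduct, and we do not treat other Cartan types or composite orders.

\section{Exceptional $p$-DG modules}\label{sec-exc}

\subsection{Conventions}

Throughout, $\Bbbk$ is a field of characteristic $p>0$, and $\dif$ has degree $2$ and satisfies $\dif^p=0$. We refer to \cite{Qi1} and \cite[Chapter 2]{EQ1} for the derived category $\DC(A)$ of a $p$-DG algebra or category $A$, and for its compact part $\DC^c(A)$. Modules are graded right modules, and an object $W$ of a $p$-DG category is identified with the module $\HOM(-,W)$. The shift $\{1\}$ raises degrees and acts on $K_0$ by $q$. The symbol $\simeq$ denotes quasi-isomorphism.

Thick subcategories are assumed stable under grading shifts. They are then stable under tensoring with finite-dimensional $p$-complexes. A module is \emph{perfect} if it lies in the thick subcategory of the homotopy category generated by the representable modules. Perfect modules form a model of $\DC^c(A)$, which we use to define higher $K$-groups, and $\RHOM(P,-)=\HOM(P,-)$ for perfect $P$. A $p$-complex is \emph{finite} if it is quasi-isomorphic to a finite-dimensional one.

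\begin{lemma}\label{lem-basic}
\begin{itemize}
\item[(i)] If $V$ is a finite-dimensional $p$-complex which is not acyclic, then any $p$-DG module $M$ is a summand of $V^*\otimes V\otimes M$.
\item[(ii)] A finitely generated $p$-DG module $M$ over $\Bbbk[x_1,\dots,x_n]$, where $\dif x_k=x_k^2$, is finite as a $p$-complex.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), $V$ has a summand whose dimension is prime to $p$, so $\Bbbk$ is a summand of $V^*\otimes V$. In (ii), the space $\ker\dif/\operatorname{im}\dif^{p-1}$ counts the non-free indecomposable summands of the $p$-complex $M$. It is finitely generated over $\Bbbk[x_1^p,\dots,x_n^p]$, and it is killed by $x_k^p=-\dif^{p-1}(x_k)$.
\end{proof}

\subsection{Exceptional collections}

The next lemma is standard; compare \cite{BK}.

\begin{lemma}\label{lem-sod}
Let $\mathcal T\subset\DC^c(A)$ be the thick subcategory generated by two thick subcategories $\mathcal T_1,\mathcal T_2$ with $\mathrm{Hom}(\mathcal T_1,\mathcal T_2)=0$. Then $\mathcal T_1\to\mathcal T/\mathcal T_2$ is an equivalence, and $K_n(\mathcal T)=K_n(\mathcal T_1)\oplus K_n(\mathcal T_2)$.
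\end{lemma}

\begin{proof}
The objects $M$ which fit into a triangle $M_1\to M\to M_2$ with $M_k\in\mathcal T_k$ form a triangulated subcategory. The triangle is functorial in $M$, so an idempotent of $M$ splits it. Thus every object of $\mathcal T$ has such a triangle. This gives the equivalence, and the additivity theorem gives the rest.
\end{proof}

\begin{defn}
A compact object $P$ is \emph{exceptional} if the unit $\Bbbk\to\RHOM(P,P)$ is a quasi-isomorphism. A \emph{full exceptional collection} in $\mathcal T$ is a totally ordered set of exceptional objects which generates $\mathcal T$ as a thick subcategory and satisfies $\RHOM(P,P')\simeq0$ for $P>P'$.
\end{defn}

Each exceptional object generates a copy of $\DC^c(\Bbbk)$. In that category, $\Bbbk,\Bbbk\{1\},\dots,\Bbbk\{2p-3\}$ is a full exceptional collection in the ordinary sense of \cite{BK}. Lemma \ref{lem-sod} therefore gives the following.

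\begin{cor}\label{cor-exc}
A full exceptional collection in $\mathcal T$ is an $\Op$-basis of $K_0(\mathcal T)$. If one exists, then $K_n(\mathcal T)\cong K_0(\mathcal T)\otimes_\Z K_n(\Bbbk)$.\hfill$\square$
\end{cor}

\subsection{Divided powers of the differential}

Let $H$ be the divided power Hopf algebra with basis $\dif^{(n)}$, $n\geq0$, where $\dif^{(1)}=\dif$. It is the union of the finite-dimensional Hopf algebras $H_r$ spanned by the $\dif^{(n)}$ with $n<p^r$. We record an action of $H$ by the series $g=\sum_nt^n\dif^{(n)}$. For instance, $H$ acts on $\Bbbk[x]$ by $g(x)=x/(1-tx)$. Operations of this kind on nilHecke algebras appear in \cite{BCo}.

Call a graded $H$-module, bounded below, \emph{strongly acyclic} if it is free over every $H_r$. The module $x\Bbbk[x]$ is an example, because $\dif^{(n)}x=x^{n+1}$. Tensoring with a bounded below module preserves strong acyclicity. If two terms of a short exact sequence are strongly acyclic, so is the third.

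\begin{lemma}\label{lem-split}
Let $0\to N\to M\to V\to0$ be an exact sequence of graded $H$-modules, with $N$ strongly acyclic and $V$ finite-dimensional. Then it has a unique $H$-linear splitting of degree zero.
\end{lemma}

\begin{proof}
Free $H_r$-modules are injective, so there is a splitting over $H_r$. Two such splittings differ by an $H_r$-invariant of degree zero in the free module $V^*\otimes N$. These invariants lie at least $2(p^r-1)$ above the lowest degree of $V^*\otimes N$. For large $r$ the splitting is therefore unique, and hence independent of $r$.
\end{proof}

\section{$p$-DG KLR algebras}\label{sec-KLR}

\subsection{The differential}

Let $I$ be the vertex set of the Dynkin diagram, and write $i\cdot j=\alpha_i\cdot\alpha_j$. Choose an orientation, and let $h_{ij}\in\{0,1\}$ be the number of arrows $i\to j$. Let $\nu$ be a sum of $n$ simple roots. The KLR algebra $R_\nu$ \cite{KL1,Ro} acts faithfully on $\bigoplus_\bi\Bbbk[x_1,\dots,x_n]v_\bi$, where $\bi$ runs over the words of weight $\nu$. It is generated by the projections $e(\bi)$, the dots $x_k$ and the crossings $\tau_k$. On two adjacent strands labelled $i,j$, with $s$ exchanging $x_1$ and $x_2$,
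\[
\tau(fv_{ii})=\frac{f-sf}{x_1-x_2}\,v_{ii},\qquad \tau(fv_{ij})=(x_1-x_2)^{h_{ij}}(sf)\,v_{ji}\quad(i\neq j).
\]
We have $\deg x=2$, $\deg\tau=-i\cdot j$, and
\begin{equation}\label{eq-slide}
\tau x_1-x_2\tau=x_1\tau-\tau x_2=\delta_{ij}.
\end{equation}
Dotted reduced diagrams form a basis of $R=\bigoplus_\nu R_\nu$, and symmetric polynomials in the dots of one color are central. There is an anti-automorphism $\psi$ fixing the generators.

Let $H$ act on the polynomial representation by
\[
g(fv_\bi)=g(f)\prod_{l<k}(1-tx_k)^{\delta_{i_li_k}-h_{i_li_k}}\,v_\bi .
\]
Conjugating the generators by $g$ gives $g(x)=x/(1-tx)$ and
\[
g(\tau)=(1-tx_2)\,\tau\,(1-tx_1)\quad(i=j),\qquad g(\tau)=(1-tx_2)^{i\cdot j}\tau\quad(i\neq j).
\]
So $H$ acts on $R$, compatibly with horizontal concatenation. The terms linear in $t$ define the $p$-differential
\begin{equation}\label{eq-dif}
\dif x=x^2,\qquad \dif\tau=-\delta_{ij}-(i\cdot j)\,x_2\tau,
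\end{equation}
which is the differential $\dif_{-1}$ of \cite{KQ}. We will often use the following form of these formulas.
\begin{quote}
$(*)$ Modulo diagrams with fewer crossings, each crossing multiplies the action of $g$ by $(1-tx)^{i\cdot j}$, where $x$ is the dot on the line that rises to the right.
\end{quote}

Write $E_\bi=e(\bi)R$ and $M_\bi=Me(\bi)$, and call $\bi$ a \emph{word of $M$} if $M_\bi\neq0$. Let $\circ$ be the induction product and $\Res_{\alpha,\beta}$ the restriction to $R_\alpha\otimes R_\beta$. Both are exact.

\begin{lemma}\label{lem-onesided}
\begin{itemize}
\item[(i)] If $M$ is acyclic, then $M\circ N$ is acyclic for every $p$-DG module $N$. The same holds for strong acyclicity and finitely generated $H$-equivariant modules.
\item[(ii)] The module $\Res_{\alpha,\beta}E_\bk$ has a finite $p$-DG filtration with subquotients $P\boxtimes E_\bj$, where $P$ is a $p$-DG module which is finitely generated and projective over $R_\alpha$.
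\end{itemize}
\end{lemma}

\begin{proof}
The space $(M\circ N)_\bk$ is a direct sum of spaces $M_\bi\otimes N_\bj$ indexed by shuffles. Filter it by the number of crossings. The strands of $N$ end at the top right, so they rise to the right at every crossing of a shuffle. By $(*)$, the subquotients are tensor products $M_\bi\otimes N'_\bj$ in which only the action on the second factor has changed. This proves (i).

In (ii), the module is a direct sum of modules $E_\bi\boxtimes E_\bj$ indexed by shuffles. Now the strands of weight $\alpha$ start at the bottom left, so only the differential on $E_\bi$ changes in the associated graded.
\end{proof}

\subsection{Standard modules}

Choose a real linear form $\vartheta$ whose values on the simple roots are linearly independent over $\mathbb Q$. The \emph{slope} of a nonzero sum $\nu$ of simple roots is $\vartheta(\nu)/\mathrm{ht}(\nu)$. The only such sums with the same slope as a root $\beta$ are the multiples of $\beta$. Ordering the positive roots by slope gives a convex order.

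Let $\mathbf f$ be Lusztig's integral form of the positive half of the quantum group, with generators $\theta_i$. It is the Grothendieck ring of finitely generated projective $R$-modules, with $\theta_i=[E_i]$ \cite{KL1}. We use the following results of \cite{Mc} and \cite[Sections 3 and 4]{BKM}, valid over any field; see \cite[Section 2]{KS} for a summary.

\begin{itemize}
\item[(S1)] For each positive root $\beta$ there is a simple module $L(\beta)$ such that every prefix of every word of $L(\beta)$ has slope at most that of $\beta$. All powers $L(\beta)^{\circ a}$ are absolutely simple. Among modules with no other composition factors, $L(\beta)$ has a projective cover $\Delta(\beta)$, in which it has multiplicity $(1-q^2)^{-1}$.
\item[(S2)] We have $\END(\Delta(\beta))=\Bbbk[z]$ with $\deg z=2$, and $\END(\Delta(\beta)^{\circ a})$ is the nilHecke algebra on $z_1,\dots,z_a$. Thus $\Delta(\beta)^{\circ a}$ is a sum of $[a]!$ copies of a module $\Delta(\beta^a)$, whose endomorphisms are the symmetric polynomials $\sym_a$.
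\item[(S3)] For a Kostant partition $\pi=(\beta_1^{m_1},\beta_2^{m_2},\dots)$ with $\beta_1>\beta_2>\cdots$, put $\Delta(\pi)=\Delta(\beta_1^{m_1})\circ\Delta(\beta_2^{m_2})\circ\cdots$. Finitely generated projective modules have finite filtrations by shifts of these modules, and $\mathrm{Ext}^1(\Delta(\pi),\Delta(\pi'))=0$ unless $\pi<\pi'$ lexicographically. The classes $[\Delta(\pi)]$ form a basis of $\mathbf f$. The modules $\bar\Delta(\pi)=L(\beta_1)^{\circ m_1}\circ L(\beta_2)^{\circ m_2}\circ\cdots$ form a basis of the lattice dual to $\mathbf f$ under $\dim_q\HOM$.
\item[(S4)] A non-simple positive root $\beta$ is a sum of positive roots $\gamma>\gamma'$ for which there is an exact sequence
\[
0\to\Delta(\gamma)\circ\Delta(\gamma')\{1\}\xrightarrow{\ \phi\ }\Delta(\gamma')\circ\Delta(\gamma)\to\Delta(\beta)\to0.
\]
\end{itemize}

Fix a positive root $\beta$, of slope $\mu$. Let $A$ be the quotient of $R$ by the idempotents of the words which have a prefix of slope $>\mu$. For $c\geq1$, let $J_c\subset A$ be the ideal generated by the words which have a prefix of weight $c'\beta$ for some $c'\geq c$. Put
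\[
A'=A/J_1,\qquad C_a=A_{a\beta}.
\]
All these ideals are $H$-stable.

A prefix of a shuffle is a shuffle of prefixes. Hence induction preserves $A$-modules. Also, $\Res_{a\beta,\nu-a\beta}$ takes $A$-modules to $C_a\otimes A$-modules. It follows that $C_a\circ A_{\nu-a\beta}$ represents this restriction functor on $A_\nu$-modules, so that
\begin{equation}\label{eq-rep}
C_a\circ A_{\nu-a\beta}\cong\textstyle\bigoplus_\bi e(\bi)A_\nu\qquad(\text{sum over words $\bi$ with a prefix of weight $a\beta$}).
\end{equation}
For a $C_a$-module $N$ and an $A'$-module $Z$, the same observation on shuffles gives
\begin{equation}\label{eq-res}
\Res_{a\beta,*}(N\circ Z)=N\boxtimes Z,\qquad \Res_{b\beta,*}(N\circ Z)=0\quad(b>a).
\end{equation}

\begin{lemma}\label{lem-layers}
\begin{itemize}
\item[(i)] As a module, $C_a$ is a finite direct sum of shifts of $\Delta(\beta^a)$.
\item[(ii)] For the largest root, $A=R$. The algebra $A'$ for $\beta$ is the algebra $A$ for the next smaller root, and is $\Bbbk$ for the smallest root.
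\item[(iii)] For $P=e(\bk)A$ and $c\geq 1$, the module $PJ_c/PJ_{c+1}$ has a finite $p$-DG filtration with subquotients $N\circ e(\bj)A'$, where $N$ is a finitely generated $p$-DG $C_c$-module.
\end{itemize}
\end{lemma}

\begin{proof}
By (S3), $E_\bk$ has a standard filtration in which lexicographically larger partitions occur lower. Suppose that $\pi$ begins with $\gamma^m$. Then $\Delta(\pi)$ is generated by words with a prefix of weight $m\gamma$, and none of its words has a prefix of larger slope, or of weight $m'\gamma$ with $m'>m$. Hence $P$ is the quotient of $E_\bk$ formed by the sections with $\gamma\leq\beta$. Likewise $M=PJ_c/PJ_{c+1}$ is formed by the sections with $\gamma=\beta$ and $m=c$. This proves (ii). It also proves (i), because $\Delta(\beta^a)$ has no self-extensions.

Write $\Res=\Res_{c\beta,*}$. By \eqref{eq-res}, the counit $\mathrm{Ind}\,\Res\to\mathrm{id}$ is an isomorphism on each section of $M$, and hence on $M$. It commutes with $\dif$. The module $\Res M=\Res(P/PJ_{c+1})$ is a quotient of $\Res E_\bk$ on which the action factors through $C_c\otimes A'$.

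We claim that it is the largest such quotient. Let $L$ be any $C_c\otimes A'$-module. The words of the module coinduced from $L$ are shuffles of words of $L$, so that module is an $A/J_{c+1}$-module. By adjunction, every map $\Res E_\bk\to L$ factors through $\Res(P/PJ_{c+1})$, which proves the claim. Thus
\[
\Res M=\Res E_\bk\otimes_{R\otimes R}(C_c\otimes A').
\]
The filtration in Lemma \ref{lem-onesided}(ii) has projective subquotients, so it survives this tensor product. This proves (iii).
\end{proof}

\subsection{Differentials on root modules}

We first normalize $z$, using the affinization of \cite{KKK}. The relations of $R$ are unchanged when all dots are replaced by $x_k+z$. This substitution makes $L(\beta)\otimes\Bbbk[z]$ an $R$-module. Write $\beta=\sum_ib_i\alpha_i$. Central elements of positive degree kill $L(\beta)$, so on the new module
\begin{equation}\label{eq-center}
\prod_{k:\,i_k=i}(u-x_k)\quad\text{acts as}\quad(u-z)^{b_i}.
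\end{equation}
Some $b_i$ is prime to $p$, so $z$ acts through the center of $R$. The module therefore has simple head $L(\beta)$, and by (S1) it is $\Delta(\beta)$. In particular $\Delta(\beta)$ is free over $\Bbbk[z]$.

By \eqref{eq-center}, any $H$-equivariant structure on $\Delta(\beta)$ satisfies $g(z)=z/(1-tz)$. Given one, let $\Delta(\beta)\langle c\rangle$ be the same module with $g$ replaced by $(1-tz)^cg$. Up to a grading shift, $z\Delta(\beta)\langle c\rangle\cong\Delta(\beta)\langle c-1\rangle$.

\begin{lemma}\label{lem-root}
The module $\Delta(\beta)$ has an $H$-equivariant structure for which $\Delta(\beta)\langle-1\rangle$ is strongly acyclic.
\end{lemma}

\begin{proof}
For a simple root, $z\Delta(\beta)=x\Bbbk[x]$. Otherwise take $\gamma,\gamma'$ as in (S4), with endomorphisms $z,z'$, and use induction on the height.

By (S1), the only shuffle contributing to $\Res_{\gamma,\gamma'}(\Delta(\gamma')\circ\Delta(\gamma))$ is the one exchanging the two blocks. By $(*)$ and \eqref{eq-center}, it multiplies $g$ by $(1-tz)^{\gamma\cdot\gamma'}=(1-tz)^{-1}$. So the restriction is $\Delta(\gamma)\langle-1\rangle\boxtimes\Delta(\gamma')\{1\}$. Adjunction gives an equivariant map
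\[
\Delta(\gamma)\langle-1\rangle\circ\Delta(\gamma')\{1\}\to\Delta(\gamma')\circ\Delta(\gamma),
\]
which commutes with $z$ and $z'$. It spans the space of maps of its degree, so it is a multiple of $\phi$. This gives an equivariant structure on the cokernel $\Delta(\beta)$.

On the cokernel, $z$ and $z'$ act by scalar multiples of the endomorphism $z$ of $\Delta(\beta)$. Comparing roots in \eqref{eq-center} shows that both scalars are $1$. Multiplying the sequence (S4) by $z'$ gives, up to shifts,
\[
0\to\Delta(\gamma)\langle-1\rangle\circ\Delta(\gamma')\langle-1\rangle\to\Delta(\gamma')\langle-1\rangle\circ\Delta(\gamma)\to\Delta(\beta)\langle-1\rangle\to0.
\]
The first two terms are strongly acyclic by Lemma \ref{lem-onesided}(i). Hence so is the third.
\end{proof}

\begin{prop}\label{prop-divided}
For each $a\geq0$ there is a $p$-DG structure $\Delta_a$ on a shift of $\Delta(\beta^a)$, and a finite-dimensional $p$-complex $V_a$, such that
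\[
\Delta_a\cong\sym_a\otimes V_a\quad\text{over }\sym_a,\qquad C_a\cong V_a^*\otimes\Delta_a\quad\text{over }C_a,
\]
compatibly with the differentials. If $a\geq p$, then $V_a$ is acyclic.
\end{prop}

\begin{proof}
Put $\Delta=\Delta(\beta)$ and $N=\Delta\circ\Delta\langle-1\rangle\circ\dots\circ\Delta\langle1-a\rangle$. It is free over $\Bbbk[z_1,\dots,z_a]$. Let $\tau_k$ now denote the nilHecke generators in (S2), normalized by \eqref{eq-slide}. The operators $s_k=1-(z_k-z_{k+1})\tau_k$ define an action of the symmetric group $S_a$ on $N$.

\emph{Step I. This action commutes with $g$.} A twist which is symmetric in $z_k,z_{k+1}$ commutes with $s_k$, so we may assume $a=2$. Only two shuffles contribute to $\Res_{\beta,\beta}(\Delta\circ\Delta)$. The identity gives the endomorphisms $\Bbbk[z_1,z_2]$, and the exchange of blocks gives $\tau$ modulo these. By $(*)$ and \eqref{eq-center}, on $\Delta\circ\Delta$ we have $g(\tau)\equiv(1-tz_2)^2\tau$ modulo polynomials. On $N$ this becomes
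\[
g(\tau)\equiv(1-tz_1)(1-tz_2)\tau .
\]
Since $g(z_1-z_2)=(z_1-z_2)/(1-tz_1)(1-tz_2)$, we get $g(s)=s+f$ with $f\in\Bbbk[z_1,z_2][[t]]$. Applying $g$ to $sz_1=z_2s$ gives $f\cdot g(z_1-z_2)=0$. So $f=0$.

\emph{Step II. The two isomorphisms.} Let $\Delta_a=N^{S_a}$, the joint kernel of the $\tau_k$. By Morita theory for the nilHecke algebra, $\Delta_a$ is a shift of $\Delta(\beta^a)$, it is free over $\sym_a$, and $N=\Bbbk[z_1,\dots,z_a]\otimes_{\sym_a}\Delta_a$.

For a nonempty set $S\subset\{1,\dots,a\}$, consider the submodule $(\prod_{k\in S}z_k)N$. By Step I we may assume $1\in S$ when computing it as an $H$-module. It is then a product with first factor $\Delta\langle-1\rangle$, so it is strongly acyclic by Lemmas \ref{lem-root} and \ref{lem-onesided}. These submodules are the terms of the Koszul resolution of $\mathfrak mN$, where $\mathfrak m=(z_1,\dots,z_a)$. Hence $\mathfrak mN$ is strongly acyclic.

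Put $V_a=N/\mathfrak mN=\Bbbk\otimes_{\sym_a}\Delta_a$, on which $S_a$ acts trivially. By Lemma \ref{lem-split}, the projection $N\to V_a$ has a unique $H$-linear section. By uniqueness it is $S_a$-invariant, so its image lies in $\Delta_a$. Nakayama's lemma gives $\Delta_a\cong\sym_a\otimes V_a$.

By Lemma \ref{lem-layers}(i), $\Delta_a$ is a projective generator for $C_a$. The action therefore identifies $C_a$ with $\END_{\sym_a}(\Delta_a)=V_a^*\otimes\Delta_a$. In particular $V_a$ is the simple $C_a$-module, a shift of $L(\beta)^{\circ a}$.

\emph{Step III. Acyclicity.} Let $a=p$, and let $e_k\in\sym_p$ be the elementary symmetric polynomials. The central element $\omega=\prod_kx_k^p$ of $R_{p\beta}$ acts on $\Delta_p$ as a power $e_p^m$, by \eqref{eq-center}. Since
\[
\omega=-\dif^{p-1}\Bigl(x_1\prod_{k>1}x_k^p\Bigr),
\]
its action is null-homotopic through a $\sym_p$-linear homotopy.

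We have $\dif e_k=e_1e_k-(k+1)e_{k+1}$, with $e_{p+1}=0$. So the ideal $(e_1,\dots,e_{p-1})$ is $\dif$-stable, and the quotient $\Bbbk[e_p]$ has zero differential. Thus $e_p^m$ is null-homotopic on $\Bbbk[e_p]\otimes V_p$. Its component $1\otimes V_p\to e_p^m\otimes V_p$ is the identity, so $V_p$ is acyclic.

For $a>p$, the simple modules $V_a$ and $V_p\circ V_{a-p}$ agree up to a shift. Their differentials differ by an endomorphism of degree $2$, which must vanish. So $V_a$ is acyclic by Lemma \ref{lem-onesided}(i).
\end{proof}

Call $a$ \emph{active} if $V_a$ is not acyclic. Thus $0$ is active, and every active $a$ is less than $p$.

\begin{cor}\label{cor-cusp}
If $a$ is not active, every $p$-DG $C_a$-module is acyclic. If $a$ is active, then $\Delta_a$ is perfect and exceptional, and every finitely generated $p$-DG $C_a$-module is quasi-isomorphic to $\Delta_a\otimes W$ for a finite-dimensional $p$-complex $W$.
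\end{cor}

\begin{proof}
For any $p$-DG $C_a$-module $N$, put $W=\HOM(\Delta_a,N)$. Then $N=\HOM(C_a,N)\cong V_a\otimes W$ as a $p$-complex, which proves the first claim.

Let $a$ be active. Then $\Delta_a$ is a summand of $V_a\otimes C_a$ by Lemma \ref{lem-basic}(i), so it is perfect. Since $a<p$, we have $\sym_a\simeq\Bbbk$ \cite[Lemma 3.2]{EQ1}. Hence $\Delta_a$ is exceptional, and evaluation $\Delta_a\otimes W\to N$ is a quasi-isomorphism. If $N$ is finitely generated, then it is finite by Lemma \ref{lem-basic}(ii). So is $W$, being a summand of $V_a^*\otimes N$.
\end{proof}

\subsection{The Grothendieck ring of $R$}

\begin{prop}\label{prop-step}
For active $a$, the functor $Z\mapsto\Delta_a\circ Z$ on perfect $A'_{\nu-a\beta}$-modules is a fully faithful functor $\DC^c(A'_{\nu-a\beta})\to\DC^c(A_\nu)$. The images generate $\DC^c(A_\nu)$, and there are no nonzero morphisms from the image for $b$ to the image for $a$ when $b>a$.
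\end{prop}

\begin{proof}
We omit the weights from the notation. Let $\DC_a\subset\DC(A)$ be the thick subcategory generated by the modules $C_b\circ A$ with $b\geq a$. These are perfect by \eqref{eq-rep}, and $\DC_0=\DC^c(A)$. We show by descending induction that $\DC_a$ is generated by the modules $\Delta_b\circ A'$ with $b\geq a$ active.

If $a$ is not active, then $C_a\circ A$ is acyclic by Lemma \ref{lem-onesided}(i). If $a$ is active, then $\Delta_a\circ A$ is perfect and generates the same thick subcategory as $C_a\circ A$. By Lemma \ref{lem-layers}(iii), the kernel of
\begin{equation}\label{eq-surj}
\Delta_a\circ A\to\Delta_a\circ A'
\end{equation}
is filtered by modules $(\Delta_a\circ N)\circ e(\bj)A'$. Here $\Delta_a\circ N$ is a finitely generated $C_b$-module with $b>a$. By Lemma \ref{lem-onesided}(i), the induction product preserves quasi-isomorphisms in its \emph{left} factor. So Corollary \ref{cor-cusp} shows that each of these modules is acyclic, or is quasi-isomorphic to $(\Delta_b\circ e(\bj)A')\otimes W$ with $b$ active and $W$ finite-dimensional. Thus the kernel of \eqref{eq-surj} lies in $\DC_{a+1}$, which completes the induction.

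Let $Z$ be a $p$-DG $A'$-module. By \eqref{eq-rep} and \eqref{eq-res}, we have $\RHOM(\DC_{a+1},\Delta_a\circ Z)\simeq0$. This gives the vanishing statement. Together with \eqref{eq-surj}, it also gives
\[
\RHOM(\Delta_a\circ A',\Delta_a\circ Z)\simeq\HOM(\Delta_a\circ A,\Delta_a\circ Z)=\HOM(\Delta_a\boxtimes A,\Delta_a\boxtimes Z)=\sym_a\otimes Z\simeq Z .
\]
So the map $\HOM(Z',Z)\to\RHOM(\Delta_a\circ Z',\Delta_a\circ Z)$ is a quasi-isomorphism for $Z'=A'$, and hence for all perfect $Z'$.
\end{proof}

Let $u^+$ be the subalgebra of $\mathbf f\otimes\Op$ generated by the $\theta_i$. Let $r_\nu$ be the number of Kostant partitions of $\nu$ in which all multiplicities are less than $p$.

\begin{thm}\label{thm-half}
The category $\DC^c(R_\nu)$ has a full exceptional collection with $r_\nu$ objects. There is an isomorphism of $\Op$-algebras $\bigoplus_\nu K_0(\DC^c(R_\nu))\cong u^+$ sending $[E_i]$ to $\theta_i$. Moreover, $u^+$ is a direct summand of $\mathbf f\otimes\Op$.
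\end{thm}

\begin{proof}
Apply Proposition \ref{prop-step} to each positive root in turn, using Lemma \ref{lem-layers}(ii). This produces a full exceptional collection with $r\leq r_\nu$ objects. So $K=K_0(\DC^c(R_\nu))$ is free of rank $r$.

The modules $L(\beta)=\Delta(\beta)/z\Delta(\beta)$ have $p$-DG structures, and hence so do the $\bar\Delta(\pi)$. By the duality in (S3), the classes $[\RHOM(P,\bar\Delta(\pi))]\in\Op$ determine an element $\chi(P)\in\mathbf f_\nu\otimes\Op$. This defines a linear map $\chi$ on $K$, with $\chi(E_\bi)=\theta_{i_1}\cdots\theta_{i_n}$.

Let $S$ be the span of the $[\Delta(\pi)]$ with all multiplicities less than $p$. It is a free summand of $\mathbf f_\nu\otimes\Op$ of rank $r_\nu$; let $\mathrm{pr}$ be the projection onto it. By (S4), each $[\Delta(\beta)]$ is an iterated $q$-commutator of the $\theta_i$. Since $[m]!$ is invertible in $\Op$ for $m<p$, we get $S\subset u^+$.

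Thus $\mathrm{pr}\circ\chi$ already maps the span of the $[E_\bi]$ onto $S$. As $r\leq r_\nu$, it follows that $r=r_\nu$ and that $\mathrm{pr}\circ\chi$ is bijective. Hence the $[E_\bi]$ span $K$, and $\chi$ is injective with image $u^+_\nu=S$. It is multiplicative, since $E_\bi\circ E_\bj=E_{\bi\bj}$.
\end{proof}

\section{A periodic $2$-category}\label{sec-periodic}

\subsection{The category $\BC_Y$}

Fix a subgroup $Y\subset pX$. For $\la\in X/Y$, the pairing $\la_i=\langle\alpha_i^\vee,\la\rangle$ is well defined modulo $p$.

\begin{defn}
The graded $2$-category $\BC_Y$ has object set $X/Y$. Its $1$-morphisms are the words in $E_i1_\la\colon\la\to\la+\alpha_i$ and $F_i1_\la\colon\la\to\la-\alpha_i$. Its $2$-morphisms are generated by the dots and crossings on the $E_i$, and by maps of degree zero
\[
\eta\colon1_\la\to F_iE_i1_\la,\qquad\epsilon\colon E_iF_i1_\la\to1_\la .
\]
The relations are those of $R$, together with the two zigzag relations for $\eta$ and $\epsilon$. The differential is given by \eqref{eq-dif} and
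\begin{equation}\label{eq-cups}
\dif\eta=(1+\la_i)\,x\eta,\qquad\dif\epsilon=(1-\la_i)\,\epsilon x,
\end{equation}
with the dot on the strand $E_i$.
\end{defn}

In a zigzag the two coefficients are $1+\la_i$ and $1-(\la_i+2)$ for some $\la$, so $\dif$ respects the relations. Also $\dif^p\eta=\prod_{n=1}^p(n+\la_i)\,x^p\eta=0$, and similarly $\dif^p\epsilon=0$. Thus $\BC_Y$ is a $p$-DG $2$-category. The weights enter only through \eqref{eq-cups}.

Let $\sigma\colon E_jF_i1_\la\to F_iE_j1_\la$ be the mate $(F_iE_j\epsilon)(F_i\tau F_i)(\eta E_jF_i)$ of the crossing. It has degree $-i\cdot j$. Its differential is the mate of
\[
\dif\tau+(\la_i+i\cdot j-1)\,\tau x_1+(1-\la_i)\,x_2\tau,
\]
which equals $\delta_{ij}\la_i$ by \eqref{eq-slide}. Therefore
\begin{equation}\label{eq-sigma}
\dif\sigma=\delta_{ij}\,\la_i\,\eta\epsilon .
\end{equation}

\subsection{Morphisms out of ordered words}

A word $E_\bi F_\bj$ is called \emph{ordered}. Write $\bar\bj$ for the reverse of $\bj$. Forgetting weights and differentials, $\BC_Y$ acts on graded $R$-modules. Here $E_i$ acts by $E_i\circ-$, and $F_i$ acts by the right adjoint, given by $(F_iM)_\bj=M_{i\bj}$. We write $W\cdot\Bbbk$ for the value of a word $W$ on the module $\Bbbk=R_0$. The following lemma is close to the faithfulness theorem of \cite{Qu}.

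\begin{lemma}\label{lem-hom}
There are isomorphisms $\HOM(E_\bi F_\bj,W)\cong(WE_{\bar\bj}\cdot\Bbbk)_\bi$, natural in the word $W$.
\end{lemma}

\begin{proof}
By adjunction we may assume that $\bj$ is empty. Put $\Phi(W)=\bigoplus_\bi\HOM(E_\bi,W)$. The action defines an $R$-module map $\mathrm{ev}\colon\Phi(W)\to W\cdot\Bbbk$.

Horizontal composition and adjunction give maps
\[
E_i\circ\Phi(W)\to\Phi(E_iW),\qquad F_i\Phi(W)\xrightarrow{\ \sim\ }\Phi(F_iW),
\]
which are natural in $W$. By induction on the length of $W$, they define $\kappa_W\colon W\cdot\Bbbk\to\Phi(W)$. Both maps commute with $\mathrm{ev}$, so $\mathrm{ev}\,\kappa=\mathrm{id}$.

The first map is compatible with dots and crossings. The second sends $f\colon E_iE_\bi\to W$ to $(F_if)(\eta E_\bi)$, with inverse $f'\mapsto(\epsilon W)(E_if')$. Hence the two maps together are compatible with $\eta$ and $\epsilon$. So $\kappa$ is natural for all $2$-morphisms. Since $\kappa_{E_\bi}$ sends $e(\bi)$ to the identity, naturality gives $\kappa\,\mathrm{ev}(f)=f$ for each $f\colon E_\bi\to W$.
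\end{proof}

\begin{cor}\label{cor-mackey}
For an ordered word $Z$ and any words $W,W'$, composition with $\sigma$ and with the maps $x^n\eta$ gives a bijection
\[
\HOM(Z,WE_jF_iW')\ \oplus\ \delta_{ij}\,\bigl(\Bbbk[x]\eta\otimes\HOM(Z,WW')\bigr)\ \longrightarrow\ \HOM(Z,WF_iE_jW').
\]
\end{cor}

\begin{proof}
For any $R$-module $M$, these maps give an isomorphism $E_jF_iM\oplus\delta_{ij}(\Bbbk[x]\otimes M)\cong F_iE_jM$. This is the Mackey formula of \cite[Section 3]{KK}, obtained by sorting shuffles according to the origin of the first strand. Now apply Lemma \ref{lem-hom}.
\end{proof}

\begin{cor}\label{cor-ordered}
Let $\bi,\bj,\bi',\bj'$ have weights $\alpha,\beta,\alpha',\beta'$. The space $\HOM(E_\bi F_\bj1_\la,E_{\bi'}F_{\bj'}1_\la)$ has a basis of dotted reduced diagrams, with one underlying diagram for each matching without cups. It is a finite $p$-complex, and it vanishes unless $\alpha-\alpha'=\beta-\beta'$ is a sum of simple roots or zero. For fixed $\alpha$, $\beta$ and $\la$, the words $E_\bi F_\bj1_\la$ span a full $p$-DG subcategory isomorphic to $R_\alpha\otimes R_\beta$.
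\end{cor}

\begin{proof}
The basis and the vanishing follow from Lemma \ref{lem-hom} and the basis of $R$. When $\beta=\beta'$, the matchings have no caps either. The space is then the tensor product of $\HOM_R(E_\bi,E_{\bi'})$ with the space of mates $m(f)$ of the elements $f\in\HOM_R(E_{\bar\bj'},E_{\bar\bj})$.

We compute the differential of a mate. By \eqref{eq-cups}, the nested cups $1_\mu\to F_{\bar\bk}E_\bk1_\mu$ are multiplied under $\dif$ by
\[
\ell_\bk=\sum_r\Bigl(1+\mu_{k_r}+\sum_{s>r}k_r\cdot k_s\Bigr)x_r,
\]
and the corresponding nested caps by $-\ell_\bk$. So for $f\colon E_\bk\to E_{\bk'}$ we have $\dif\,m(f)=m(\dif f+f\ell_\bk-\ell_{\bk'}f)$. This gives $\dif\,m(x)=m(x^2)$ and
\begin{equation}\label{eq-down}
\dif\,m(\tau)=m\bigl(\dif\tau+(i\cdot j)(\tau x_1-x_1\tau)\bigr)=m\bigl(\delta_{ij}-(i\cdot j)x_1\tau\bigr)=m(\psi(\dif\tau)).
\end{equation}
Hence $m\psi$ is a $p$-DG isomorphism from $R$ to the category of the words $F_\bj1_\la$, taking $E_{\bar\bj}$ to $F_\bj1_\la$.

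Finally, in a matching without cups every strand meets the source. So the morphism space is finitely generated over the dots on the source, and Lemma \ref{lem-basic}(ii) applies.
\end{proof}

\subsection{The commutation relation}

We define a perfect module $T$ and a map of $p$-DG modules $\rho\colon T\to F_iE_j1_\la$. If $i\neq j$, let $T=E_jF_i1_\la\{-i\cdot j\}$ and $\rho=\sigma$. This map commutes with $\dif$ by \eqref{eq-sigma}.

If $i=j$, let $k\in\{0,\dots,p-1\}$ be congruent to $-\la_i$. Since $\dif(x^n\eta)=(n+1+\la_i)x^{n+1}\eta$, the span $V$ of $\eta,x\eta,\dots,x^{k-1}\eta$ is a subcomplex of $\Bbbk[x]\eta$. The quotient is isomorphic to a shift of $x\Bbbk[x]$, so it is acyclic. Put
\[
T=E_iF_i1_\la\{-2\}\oplus(V\otimes1_\la),\qquad \rho(f)=\sigma f,\qquad\rho(v\otimes h)=vh .
\]
Give the second summand its usual differential. On the first summand, set
\[
\dif_Tf=\dif f+\la_i\,\eta\otimes\epsilon f .
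\]
The last term is zero when $k=0$. By \eqref{eq-sigma}, $\rho$ commutes with the differentials. By Corollary \ref{cor-mackey}, $\rho$ is injective on the values of $T$ at the ordered words $E_iF_i1_\la$ and $1_\la$. These values generate $T$, so $\dif_T^p=0$. The module $T$ is an extension of representable modules, so it is perfect.

Horizontal composition extends to perfect modules by induction, and makes $\DC^c(\BC_Y)$ a triangulated $2$-category.

\begin{defn}
Let $\mathcal I\subset\DC^c(\BC_Y)$ be the thick subcategory generated by the cones of all the maps $W\rho W'$, where $W,W'$ are words. Set
\[
\VC_Y=\DC^c(\BC_Y)/\mathcal I .
\]
\end{defn}

The subcategory $\mathcal I$ is a two-sided ideal, so composition descends to $\VC_Y$. When $X/Y$ is finite, we regard $\VC_Y$ as a monoidal category with unit $\bigoplus_\la1_\la$.

\begin{prop}\label{prop-ordered}
Let $\mathcal O\subset\DC^c(\BC_Y)$ be the thick subcategory generated by the ordered words. Then $\mathcal O\to\VC_Y$ is an equivalence. In particular, $\VC_Y$ is idempotent complete.
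\end{prop}

\begin{proof}
Let $Z$ be an ordered word. By Corollary \ref{cor-mackey}, the map $\HOM(Z,W\rho W')$ is bijective when $i\neq j$. When $i=j$ it is injective, and its cokernel is the $p$-complex
\[
(\Bbbk[x]\eta/V)\otimes\HOM(Z,WW'),
\]
which is acyclic. Hence $\mathrm{Hom}(\mathcal O,\mathcal I)=0$.

Modulo $\mathcal I$, a word $WF_iE_jW'$ is an extension of shifts of $WE_jF_iW'$ and $WW'$. By induction on the length and on the number of inversions, $\mathcal O$ and $\mathcal I$ generate $\DC^c(\BC_Y)$. Lemma \ref{lem-sod} completes the proof.
\end{proof}

\section{Decategorification}\label{sec-decat}

\subsection{Small quantum groups with periodic weights}

For $n\geq0$, the element $(n)=1+q^2+\dots+q^{2(n-1)}$ of $\Op$ depends only on $n$ modulo $p$. So it is defined for every residue $n$.

\begin{defn}
The $\Op$-algebra $u_Y$ is generated by orthogonal idempotents $1_\la$ for $\la\in X/Y$, and by elements $E_i1_\la=1_{\la+\alpha_i}E_i1_\la$ and $F_i1_\la=1_{\la-\alpha_i}F_i1_\la$, with the following relations.
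\begin{itemize}
\item[(i)] The $E_i$ satisfy all homogeneous relations that hold among the $\theta_i$ in $u^+$, and so do the $F_i$.
\item[(ii)] $F_iE_j1_\la-q^{-i\cdot j}E_jF_i1_\la=\delta_{ij}\,(-\la_i)\,1_\la$.
\end{itemize}
\end{defn}

Suppose that $Y\subset2pX$. Since $q^{2p}=1$, we may put $\mathsf F_i1_\la=q^{\la_i-1}F_i1_\la$. This substitution preserves (i), and it turns (ii) into the usual relation
\[
E_j\mathsf F_i1_\la-\mathsf F_iE_j1_\la=\delta_{ij}[\la_i]1_\la .
\]
By (ii), $u_Y1_\la$ is spanned by the image of $u^+\otimes u^+$, with the $E_i$ on the left and the $F_i$ on the right.

For $Y=0$ we obtain the idempotented small quantum group $\dot u_{\Op}(\mathfrak g)$, that is, the subalgebra of Lusztig's $\dot U\otimes\Op$ generated by the $E_i1_\la$ and $\mathsf F_i1_\la$. Indeed, $u_0$ maps onto this subalgebra. The map is injective because $\dot U1_\la\cong\mathbf f\otimes\mathbf f$ \cite[Chapter 23]{Lu2} and $u^+$ is a summand of $\mathbf f\otimes\Op$.

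For $Y=2pX$, specialize $q$ to a primitive $2p$-th root of unity in $\mathbb C$. The elements $K_i=\sum_\la q^{\la_i}1_\la$ then generate the span of the idempotents, and we obtain the finite-dimensional small quantum group with $K_i^{2p}=1$. For $p$ odd and $Y=pX$, specializing $q$ to a primitive $p$-th root of unity gives in the same way the small quantum group with $K_i^p=1$.

\subsection{The Grothendieck ring of $\VC_Y$}

Let $N$ be the number of positive roots.

\begin{thm}\label{thm-main}
Let $\mathfrak g$ be of type $A$, $D$ or $E$, let $p$ be any prime, and let $Y\subset pX$ be any subgroup.
\begin{itemize}
\item[(i)] There is an isomorphism of $\Op$-algebras $u_Y\to K_0(\VC_Y)$ sending $E_i1_\la$ and $F_i1_\la$ to their symbols.
\item[(ii)] For each $\la$, the category $\VC_Y1_\la$ has a full exceptional collection with $p^{2N}$ objects, and all its morphism complexes are finite. If $Y$ has finite index, the monoidal category $\VC_Y$ is smooth and proper.
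\item[(iii)] For all $n\geq0$, we have $K_n(\VC_Y)\cong u_Y\otimes_\Z K_n(\Bbbk)$.
\end{itemize}
\end{thm}

\begin{proof}
Identify $\VC_Y$ with $\mathcal O$ by Proposition \ref{prop-ordered}. Let $\mathcal O_{\alpha,\beta}$ be the thick subcategory generated by the words $E_\bi F_\bj1_\la$ with $\bi$ of weight $\alpha$ and $\bj$ of weight $\beta$. By Corollary \ref{cor-ordered}, these subcategories are semiorthogonal in any order refining the height of $\beta$. Morphism complexes between them are finite, and $\mathcal O_{\alpha,\beta}\cong\DC^c(R_\alpha\otimes R_\beta)$.

The external products of the collections of Theorem \ref{thm-half}, ordered lexicographically, form a full exceptional collection in $\DC^c(R_\alpha\otimes R_\beta)$. Since $\sum_\nu r_\nu=p^N$, we obtain $p^{2N}$ objects for each $\la$. If $X/Y$ is finite, then $\VC_Y$ has a finite full exceptional collection in the ordinary sense, with finite-dimensional total Ext spaces. So it is smooth and proper. This proves (ii).

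By Corollary \ref{cor-exc} and Theorem \ref{thm-half}, the map
\begin{equation}\label{eq-tri}
u^+\otimes u^+\to K_0(\VC_Y1_\la),\qquad\theta_\bi\otimes\theta_\bj\mapsto[E_\bi F_\bj1_\la],
\end{equation}
is well defined and bijective. Here $\theta_\bi=\theta_{i_1}\cdots\theta_{i_n}$, and we have used the anti-automorphism of $\mathbf f$ fixing the $\theta_i$ to undo the reversal of $\bj$. In particular, the relations (i) of $u_Y$ hold in $K_0(\VC_Y)$. The relations (ii) hold because $\rho$ is invertible in $\VC_Y$ and $[V]=(-\la_i)$.

We thus have an algebra map $u_Y\to K_0(\VC_Y)$. The bijection \eqref{eq-tri} is the composite of this map with the surjection $u^+\otimes u^+\to u_Y1_\la$. So both are bijective, which proves (i). Part (iii) follows from Corollary \ref{cor-exc}.
\end{proof}

\begin{eg}
For $\mathfrak g=\mathfrak{sl}_2$ and $Y=2p\Z$, the exceptional objects are the divided power modules $E^{(a)}F^{(b)}1_\la$ with $0\leq a,b<p$ and $\la\in\Z/2p$. The Grothendieck ring is an integral form of the restricted quantum group of dimension $2p^3$.
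\end{eg}

\subsection{Comparison with $\UC$}

Now let $Y=0$, so that $\la_i\in\Z$. By Brundan's theorem \cite{Br}, the Khovanov--Lauda $2$-category $\UC=\UC(\mathfrak g)$ \cite{KL3}, with our KLR parameters, is obtained from $\BC_0$ by inverting the maps $\sigma$ for $i\neq j$, and the maps
\begin{align}
(\sigma,\epsilon,\epsilon x,\dots,\epsilon x^{\la_i-1})&\colon E_iF_i1_\la\to F_iE_i1_\la\oplus1_\la^{\oplus\la_i}&&(\la_i\geq0),\label{eq-inv1}\\
(\sigma,\eta,x\eta,\dots,x^{-\la_i-1}\eta)&\colon E_iF_i1_\la\oplus1_\la^{\oplus-\la_i}\to F_iE_i1_\la&&(\la_i\leq0).\label{eq-inv2}
\end{align}
The usual grading is recovered by using $F_i1_\la\{\la_i-1\}$ as the generator.

The differential extends uniquely to $\UC$ by the rule $\dif(f^{-1})=-f^{-1}(\dif f)f^{-1}$. The derivation $\dif^p$ vanishes on $\BC_0$, hence on $\UC$. On strands of a single color, $\dif$ agrees on $x,\tau,\eta,\epsilon$ with the differential $\dif_{-1}$ of \cite[Definition 5.11]{EQ1}. By uniqueness the two agree everywhere. So the other cup $\eta'\colon1_\la\to E_iF_i1_\la$ satisfies
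\begin{equation}\label{eq-othercup}
\dif\eta'=x\eta'-b\,\eta',
\end{equation}
where $b$ is a bubble of degree $2$ lying outside the cup.

We use the nondegeneracy theorem of \cite{We,Du}. It says that $\Pi=\END(1_\la)$ is the tensor product of one ring of symmetric functions for each $i\in I$. It also says that each morphism space of $\UC$ is free over $\Pi$, placed at the far right. A basis is given by one reduced diagram for each matching, with arbitrary dots at one chosen point of each strand. The straightening procedure of \cite{KL3} expresses any diagram in this basis without increasing the number of crossings.

\begin{lemma}\label{lem-kill}
The induction functor $\DC^c(\BC_0)\to\DC^c(\UC)$ kills $\mathcal I$.
\end{lemma}

\begin{proof}
The functor is monoidal, so it suffices to show that $\rho$ becomes a quasi-isomorphism. This is clear for $i\neq j$. Let $i=j$ and $n=\la_i$.

If $n\leq0$, then by \eqref{eq-inv2} the map $\rho$ is injective. Its cokernel is $W\otimes1_\la$, where $W$ is the subquotient of $\Bbbk[x]\eta$ spanned by the $x^m\eta$ with $k\leq m<-n$. This $p$-complex is a sum of strings of length $p$.

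Let $n>0$. We have $\dif(\epsilon x^m)=(m+1-n)\epsilon x^{m+1}$. So the elements $f$ of $E_iF_i1_\la$ with $\epsilon x^mf=0$ for all $m<n$ form a $p$-DG submodule $T'\subset T$. By \eqref{eq-inv1}, $\rho$ is an isomorphism on $T'$, and $T/T'\cong W\otimes1_\la$. Here $W$ has a basis $w_{n-1},\dots,w_0,\eta,x\eta,\dots,x^{k-1}\eta$, in which the class of $f$ is $\sum_mw_m\otimes\epsilon x^mf$. The differential sends each basis vector to a multiple of the next, with successive coefficients $1,2,\dots,n+k-1$. Since $p$ divides $n+k$, the $p$-complex $W$ is acyclic.
\end{proof}

\begin{lemma}\label{lem-bubbles}
For ordered words $Z,Z'$, the map $\HOM_{\BC_0}(Z,Z')\otimes\Pi\to\HOM_\UC(Z,Z')$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
By Corollary \ref{cor-ordered} and nondegeneracy, the map is injective. Its cokernel has a basis indexed by the matchings with at least one cup.

Draw such a matching as follows. At the bottom, use crossings among the $E$'s and among the $F$'s, followed by nested caps in the middle. Then permute the through strands. Finally, insert nested cups $\eta'$ in the middle, in the order of their $F$-endpoints, and move their legs to their final positions by reduced diagrams.

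Filter the cokernel by the number of crossings. Each diagram $D$ contributes a summand $(\Bbbk[x_1,\dots,x_r]\otimes\Pi)D$ to the associated graded, with one variable for each strand. On it, $\dif D=\ell D$, where $\ell$ is a linear combination of dots and of bubbles of degree $2$.

Let $x_1$ be the dot on the innermost cup. The $E$-leg of this cup starts to the right of all other $E$'s, so it rises to the left at each of its crossings. By $(*)$, these crossings contribute no $x_1$ to $\ell$. Its $F$-leg rises to the right at each crossing. By \eqref{eq-down}, a downward crossing puts its dot on the line that rises to the left, so these contribute no $x_1$ either. The bubbles from \eqref{eq-othercup} all lie outside the innermost cup. They can be moved to the far right without crossing it, which adds only dots on other strands.

The only term in $x_1$ therefore comes from \eqref{eq-othercup}, and has coefficient $1$. So the summand has a shift of the acyclic $p$-complex $x_1\Bbbk[x_1]$ as a tensor factor. Hence the cokernel is acyclic.
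\end{proof}

\begin{thm}\label{thm-comparison}
The monoidal functor $\VC_0\to\DC^c(\UC(\mathfrak g),\dif)$ induces an isomorphism on $K_n$ for all $n\geq0$. Hence $K_0(\UC(\mathfrak g),\dif)\cong\dot u_{\Op}(\mathfrak g)$ as $\Op$-algebras, and
\[
K_n(\UC(\mathfrak g),\dif)\cong\dot u_{\Op}(\mathfrak g)\otimes_\Z K_n(\Bbbk).
\]
\end{thm}

\begin{proof}
The functor exists by Lemma \ref{lem-kill}, and its image generates $\DC^c(\UC)$. By Lemma \ref{lem-bubbles}, for all $P,P'\in\mathcal O1_\la$ we have
\[
\RHOM_\UC(P,P')\simeq\RHOM_{\BC_0}(P,P')\otimes\Pi .
\]
So the images of the exceptional objects of Theorem \ref{thm-main} are semiorthogonal, and each generates a copy of $\DC^c(\Pi)$. By Lemma \ref{lem-sod}, it remains to show that $\DC^c(\Bbbk)\to\DC^c(\Pi)$ is an isomorphism on $K_n$.

By \cite[Corollary 4.8 and Proposition 3.8]{EQ1}, the inclusion of $S=\Bbbk[e_p^p,e_{2p}^p,\dots]^{\otimes I}$, with zero differential, into $\Pi$ is a quasi-isomorphism. So we may replace $\Pi$ by $S$.

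We now apply the main theorem of \cite{Qi2}. It concerns a locally finite, non-negatively graded $p$-DG algebra $B$ with $B^0=\Bbbk$ and $B^d=0$ for $0<d<2p-2$. It says that $\DC^c(B)$ has a bounded $t$-structure with a finite length heart, whose simple objects are $2p-2$ consecutive grading shifts of $B$. Both $\Bbbk$ and $S$ satisfy the hypothesis, since the generators of $S$ have degree at least $2p^2$. Our functor matches their simple objects, all of which have endomorphism ring $\Bbbk$. The theorem of the heart \cite{Ba} and Quillen's d\'evissage now show that it is an isomorphism on $K_n$.
\end{proof}

For $\mathfrak{sl}_2$, the differential $\dif_1$ is conjugate to $\dif_{-1}$ under a symmetry of $\UC$ \cite[Corollary 4.9]{EQ1}. So Theorem \ref{thm-comparison} contains both cases of \eqref{eq-EQ}.

\begin{thebibliography}{KKK}
\bibitem[Ba]{Ba} C.~Barwick, On exact $\infty$-categories and the theorem of the heart, \emph{Compos. Math.} 151 (2015).
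\bibitem[BC]{BCo} A.~Beliakova and B.~Cooper, Steenrod structures on categorified quantum groups, \emph{Fund. Math.} 241 (2018).
\bibitem[BK]{BK} A.~Bondal and M.~Kapranov, Representable functors, Serre functors, and mutations, \emph{Math. USSR-Izv.} 35 (1990).
\bibitem[Br]{Br} J.~Brundan, On the definition of Kac--Moody 2-category, \emph{Math. Ann.} 364 (2016).
\bibitem[BKM]{BKM} J.~Brundan, A.~Kleshchev and P.~McNamara, Homological properties of finite type Khovanov--Lauda--Rouquier algebras, \emph{Duke Math. J.} 163 (2014).
\bibitem[CF]{CF} L.~Crane and I.~Frenkel, Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases, \emph{J. Math. Phys.} 35 (1994).
\bibitem[Du]{Du} B.~Dupont, Rewriting modulo isotopies in Khovanov--Lauda--Rouquier's categorification of quantum groups, arXiv:1907.09901.
\bibitem[EQ1]{EQ1} B.~Elias and Y.~Qi, An approach to categorification of some small quantum groups II, \emph{Adv. Math.} 288 (2016), arXiv:1302.5478.
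\bibitem[EQ2]{EQ2} B.~Elias and Y.~Qi, A categorification of quantum $\mathfrak{sl}(2)$ at prime roots of unity, \emph{Adv. Math.} 299 (2016).
\bibitem[GL]{GL} J.~Grlj and A.~Lauda, Action of the Witt algebra on categorified quantum groups, arXiv:2507.01877.
\bibitem[KK]{KK} S.-J.~Kang and M.~Kashiwara, Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras, \emph{Invent. Math.} 190 (2012).
\bibitem[KKK]{KKK} S.-J.~Kang, M.~Kashiwara and M.~Kim, Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras, \emph{Invent. Math.} 211 (2018).
\bibitem[Kh]{Kh} M.~Khovanov, Hopfological algebra and categorification at a root of unity: the first steps, \emph{J. Knot Theory Ramifications} 25 (2016).
\bibitem[KL1]{KL1} M.~Khovanov and A.~Lauda, A diagrammatic approach to categorification of quantum groups I, \emph{Represent. Theory} 13 (2009).
\bibitem[KL3]{KL3} M.~Khovanov and A.~Lauda, A categorification of quantum $\mathfrak{sl}(n)$, \emph{Quantum Topol.} 1 (2010).
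\bibitem[KQ]{KQ} M.~Khovanov and Y.~Qi, An approach to categorification of some small quantum groups, \emph{Quantum Topol.} 6 (2015).
\bibitem[KS]{KS} A.~Kleshchev and D.~Steinberg, Homomorphisms between standard modules over finite type KLR algebras, arXiv:1505.04222.
\bibitem[Lu1]{Lu1} G.~Lusztig, Quantum groups at roots of 1, \emph{Geom. Dedicata} 35 (1990).
\bibitem[Lu2]{Lu2} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[Mc]{Mc} P.~McNamara, KLR algebras and Poincar\'e--Birkhoff--Witt bases I: finite type, \emph{J. Reine Angew. Math.} 707 (2015).
\bibitem[Qi1]{Qi1} Y.~Qi, Hopfological algebra, \emph{Compos. Math.} 150 (2014).
\bibitem[Qi2]{Qi2} Y.~Qi, Stable cellularity in hopfological algebra, arXiv:2609.28295.
\bibitem[Qu]{Qu} S.~Qunell, Categorification of quantum boson algebras, arXiv:2509.12163.
\bibitem[Ro]{Ro} R.~Rouquier, 2-Kac--Moody algebras, arXiv:0812.5023.
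\bibitem[St]{St} A.~Stephens, \emph{A categorification of the positive half of quantum $\mathfrak{sl}_3$ at a prime root of unity}, Ph.D. thesis, University of Oregon.
\bibitem[We]{We} B.~Webster, Unfurling Khovanov--Lauda--Rouquier algebras, arXiv:1603.06311.
\end{thebibliography}

\end{document}
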